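\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\def\R{{\mathbb R}}
\def\cH{{\cal H}}
\def\cJ{{\cal J}}
\def\cL{{\cal L}}
\def\eps{\varepsilon}
\def\Id{{\mathrm{Id}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}

\begin{document}

\title{Embedded surfaces with antipodally symmetric prescribed mean
curvature and the failure of the Alexandrov theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and main results}
\label{sec1}

This paper deals with closed connected surfaces $\Sigma\subset\R^3$ whose
mean curvature is a given function of the outer unit normal $N$:
\begin{equation}
\label{main}
\frac{\varkappa_1+\varkappa_2}{2}=\cH(N),\qquad \cH:S^2\to(0,\infty).
\end{equation}

For constant $\cH$ the round sphere is the only immersed solution of genus
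zero (Hopf) and the only embedded solution (Alexandrov \cite{Al}). For
general $\cH$ there may be no closed solutions at all. However, if $\cH$ is
smooth and {\it even}, $\cH(-n)=\cH(n)$, then by a theorem of B. Guan and
P. Guan \cite{GG} there is a strictly convex solution. G\'alvez and Mira
\cite{GM} extended the Hopf theorem to this class: up to translations, the
Guan--Guan sphere is the only immersed solution of genus zero.

The Alexandrov theorem was extended by Bueno, G\'alvez, and Mira
\cite[Corollary 2.11]{BGM} under an additional assumption. They showed that
if an even $\cH$ is also invariant under two reflections, then every closed
embedded solution is the Guan--Guan sphere. This leaves open whether
evenness alone is enough. For the variational relative of \eqref{main}, the
equation of constant anisotropic mean curvature, the Alexandrov theorem
holds with no symmetry assumptions \cite{HLMG}.

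We show that the answer is negative (see Theorem \ref{thm1}):

\begin{itemize}
\item
{\sl for every $k\geq 1$ there is a positive even real-analytic function
$\cH$ for which \eqref{main} has a closed embedded solution of genus $6k$.}
\end{itemize}

The surfaces consist of $6k+1$ slightly deformed translates of the
Guan--Guan sphere joined by small catenoidal necks. For constant $\cH$ each
neck pulls in the direction of the normal, and a finite cluster cannot be in
equilibrium. Equation \eqref{main} is in general not variational, and the
direction of the pull is given by the kernel of the {\it adjoint} linearized
operator (\S\ref{sec2}). The main new point is that this direction can be
turned far away from the normal by a $C^0$-small change of the convex
surface (\S\ref{sec3}). In \S\ref{sec4} we use this to find clusters in
equilibrium. Some open questions are collected in \S\ref{sec5}.

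The necks are inserted in \S\ref{sec6} by a version of the gluing method of
Kapouleas \cite{Kap} and Mazzeo and Pacard \cite{MP}. This method was
applied to almost constant prescribed mean curvature by Butscher \cite{Bu},
and to mean curvature prescribed as a function of the point by Caldiroli and
Musso \cite{CM}. Since our building blocks are not close to round spheres,
we give a complete proof.

\section{The linearized equation on an ovaloid and the force map}
\label{sec2}

For a function $u$ on the unit sphere $S^2$ we put
$$
R[u]=\nabla^2u+u\,\Id .
$$
If $R[h]$ is positive definite, then $h$ is the support function of a convex
body $K_h$, whose boundary we call an ovaloid. Its point with outer normal
$n$ is $\nabla h+hn$, and the eigenvalues of $R[h]$ are its principal radii.
Hence it solves \eqref{main} with
$$
\cH_h=\tfrac12\tr R[h]^{-1}.
$$
If $h$ is even, then so is $\cH_h$.

We call an operator $Pu=\tr(aR[u])$ {\it admissible} if $a$ is a smooth
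positive definite symmetric tensor field with $\tr a=1$ which is invariant
under $n\mapsto-n$. Continuity of families of operators and of support
functions is understood in $C^\infty$. For smooth even $h$ we have
\begin{equation}
\label{lin}
\tr R[h+v]^{-1}-\tr R[h]^{-1}=-q\,P_hv+O(|R[v]|^2),\qquad q=\tr R[h]^{-2},
\end{equation}
where $P_h$ is the admissible operator with
\begin{equation}
\label{ah}
a=\frac{R[h]^{-2}}{q}=\frac{\cof R[h]^2}{\tr R[h]^2},\qquad
\cof X=(\tr X)\,\Id-X.
\end{equation}

We use the following fact, which goes back to Alexandrov (see \cite{HNY}):
{\sl a function in $W^{2,2}_{\rm loc}(\R^3)$ which is homogeneous of degree
one and solves a uniformly elliptic equation
$\sum a_{lm}\partial_l\partial_mU=0$ is linear.} Applied to the homogeneous
extension of $u$, it shows that the kernel of an admissible operator consists
of the linear functions. The index is zero, so $\dim\ker P^*=3$.

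To normalize a basis of $\ker P^*$, we fix a smooth even function
$\varpi\geq0$, $\varpi\not\equiv0$, supported outside the six caps of radius
$\pi/4$ centred at $\pm e_1,\pm e_2,\pm e_3$. We put
$Y=\varpi\cdot(\int\varpi\,n\otimes n)^{-1}n$. The {\it force map} of $P$ is
a map $\psi:S^2\to\R^3$ such that
$$
P^*\psi=0,\qquad \int_{S^2}\psi\otimes Y=\Id .
$$
It exists exactly when the equation
\begin{equation}
\label{border}
Pv+\langle\lambda,Y\rangle=f,\qquad \lambda\in\R^3,\quad
v\perp\mbox{linear functions},
\end{equation}
is uniquely solvable for every $f$, and then $\lambda=\int f\psi$. Therefore
the force map is unique and odd. It persists under small changes of $a$ and
depends on $a$ continuously. We denote the force map of $P_h$ by $\psi_h$.

Now we describe the configurations which will be glued. Take a finite
connected graph with an involution $i\mapsto-i$ which maps no edge to
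itself. To its vertices we attach points $p_i=-p_{-i}\in\R^3$, and to its
oriented edges unit vectors $n_{ij}=-n_{ji}=-n_{-i,-j}$. Let $W$ be a closed
ball centred at zero in the space of collections $w=(w_i)$,
$w_i=-w_{-i}\in\R^3$. Let $h_w$, $w\in W$, be a continuous family of even
support functions of ovaloids which have force maps. We call these data a
{\it balanced family} if the following holds for all $w\in W$:

\begin{enumerate}
\item[(B1)] if $ij$ is an edge, then $(p_j-p_i)/2$ is the point of
$\partial K_{h_w}$ with normal $n_{ij}$, and for all other pairs $i\neq j$
it lies outside $K_{h_w}$;

\item[(B2)] the linear forms $(b_i)\mapsto\langle n_{ij},b_j-b_i\rangle$,
$b_i\in\R^3$, one for each edge, are linearly independent;

\item[(B3)] for some positive continuous functions
$f_{ij}=f_{ji}=f_{-i,-j}$ on $W$, the collection
$$
w_i-\sum_jf_{ij}(w)\,\psi_{h_w}(n_{ij})
$$
lies in the interior of $W$.
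\end{enumerate}

Condition (B1) says that the bodies $p_i+K_{h_w}$ form a packing with the
given contact graph. Condition (B3) says that the total forces on the bodies
are approximately equal to the parameters $w_i$.

\section{Ovaloids with twisted force maps}
\label{sec3}

\subsection{Twisting in a cap}

In this subsection ${\cal Q}u=\tr(aR[u])$, where $a$ is smooth and positive
definite and its trace is arbitrary.

\begin{proposition}
\label{prop1}
Let $\mu:S^2\to\R^3$ satisfy ${\cal Q}^*\mu=0$. Suppose that $a=\Id$ and
$\mu=Bn$, with a constant matrix $B$, on a closed cap $C$ smaller than a
hemisphere. Let $C'$ be a smaller concentric cap and let $O$ be a rotation
about their axis. Then $a$ and $\mu$ can be changed on a compact subset of
the interior of $C$ so that again ${\cal Q}^*\mu=0$, and
$$
a=\Id,\qquad \mu=cBOn\qquad\mbox{on }C'
$$
with a constant $c>0$. The result depends continuously on the caps and on
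the angle of $O$.
\end{proposition}

{\it Proof.} The adjoint equation is linear, so we may assume that $B=\Id$.
Let the caps be centred at $e_3$. We introduce the coordinates
$$
n=\rho\,(\cos\theta,\sin\theta,s),\qquad \rho=(1+s^2)^{-1/2},
$$
in which the area element is $\rho^3d\theta\,ds$. Let $U$ be the extension of
$u$ which is homogeneous of degree one. Put $v=U(\cos\theta,\sin\theta,s)$
and $E=(-\sin\theta,\cos\theta,0)$. Then
$$
D^2U(e_3,e_3)=v_{ss},\quad D^2U(e_3,E)=v_{\theta s},\quad
D^2U(E,E)=v_{\theta\theta}+v-sv_s .
$$
Consider the operator
$$
Qv=v_{ss}+2\beta(s)v_{\theta s}+\gamma(s)(v_{\theta\theta}+v-sv_s),
\qquad \gamma=\rho^2+\beta^2 .
$$
Since $\gamma>\beta^2$, we have $\rho^{-3}Qv=\tr(aR[u])$ with a positive
definite $a$. The radial vector lies in the kernel of $D^2U$. Hence for
$\beta=0$ we get $Qv=\rho^2\Delta U=\rho^3\tr R[u]$, that is, $a=\Id$.

The factor $\rho^{-3}$ cancels the density of the area element, so the
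adjoint equation is
\begin{equation}
\label{adj}
(\mu_s+2\beta\mu_\theta+\gamma s\mu)_s+\gamma(\mu_{\theta\theta}+\mu)=0.
\end{equation}
Let $\tau(s)$ vanish near $\partial C$ and be equal to the angle of $O$ in a
neighbourhood of $C'$. Put $\beta=-\tau'/2$. Let $m$ be the solution of
$m'=-\gamma sm$ which equals $\rho$ near $\partial C$, and put
$$
\mu=m(s)\,\big(\cos(\theta+\tau),\ \sin(\theta+\tau),\ s\big).
$$
For $me^{i(\theta+\tau)}$ both brackets in \eqref{adj} vanish. For $sm$ they
are equal to $m$ and $sm$, and $m'+\gamma sm=0$. So $\mu$ solves
\eqref{adj}. Near $\partial C$ it equals $n$. Near $C'$ we have $m=c\rho$,
so $\mu=cOn$. This proves the proposition.

\subsection{Approximation by operators of ovaloids}

The operators constructed above need not have the form $P_h$. We approximate
them by such operators, using corrugations in the spirit of Nash \cite{Na}
and the correctors of periodic homogenization \cite{BLP}.

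\begin{proposition}
\label{prop2}
Let $P_w$, $w\in W$, be a continuous family of admissible operators with
force maps $\psi_w$. Let $h$ be a smooth even support function of an
ovaloid, and suppose that all $P_w$ coincide with $P_h$ in a fixed
neighbourhood of a finite set ${\cal N}=-{\cal N}$. Then for every
$\sigma>0$ there is a continuous family of even polynomials $h_w$ with
$R[h_w]>0$ such that $|h_w-h|<\sigma$, the $1$-jets of $h_w$ and $h$ agree
on ${\cal N}$, the force maps $\psi_{h_w}$ exist, and
$$
|\psi_{h_w}-\psi_w|<\sigma\quad\mbox{on }{\cal N}.
$$
\end{proposition}

{\it Proof.} Let $\Omega=-\Omega$ be a union of small open caps around the
points of ${\cal N}$ on which $P_w=P_h$. Write $R=R[h]$ and choose
$\rho_0>0$ with $R\geq\rho_0\Id$.

a) {\it Corrugations.} Let $c=c(w,n)$ be the least number for which
$c\cof a_w-R^2\geq0$. This tensor has rank at most one, so
$$
c\cof a_w=R^2+\eta\otimes\eta .
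$$
The tangent vector $\eta(w,n)$ is defined up to sign. The tensor
$\eta\otimes\eta$ is continuous and, by \eqref{ah}, vanishes on $\Omega$.

Choose a smooth even periodic function $p$ with mean value $0$, mean square
$1$, and $p\cdot\max|\eta|\geq-\rho_0/2$. A tall narrow bump minus its mean
value will do. Let $\Phi$ be an even periodic function with $\Phi''=p$.

Take finitely many disjoint small discs in an open hemisphere, outside
$\Omega$. For a disc with centre $n_0$ put
$$
\eta_0=\eta(w,n_0),\qquad \ell(n)=\langle\eta_0,n\rangle/|\eta_0|,\qquad
\omega=|\eta_0|\,\zeta,
$$
where $0\leq\zeta\leq1$ is a cut-off function supported in the disc. On this
disc we add $j^{-2}\omega\,\Phi(j\ell)$ to $h$, where $j$ is large. We add
nothing if $\eta_0=0$, and we extend the result evenly to the opposite
discs. The function $\tilde h_w$ so obtained does not depend on the signs of
the vectors $\eta_0$ and is continuous in $w$. Uniformly in $w$,
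$$
R[\tilde h_w]=R+\omega\,p(j\ell)\,\nabla\ell\otimes\nabla\ell+O(1/j).
$$
For large $j$ the eigenvalues of this tensor lie between two positive
constants which do not depend on the discs.

b) {\it Correctors.} Put
$B(n,t)=(R+\omega\,p(t)\nabla\ell\otimes\nabla\ell)^2$. Its mean value in
$t$ is
$$
\bar B=R^2+\omega^2|\nabla\ell|^2\,\nabla\ell\otimes\nabla\ell .
$$
Let $\bar P$ be the admissible operator with $a=\cof\bar B/\tr\bar B$. If
$J$ is the rotation by $\pi/2$, then
$(\cof B)(\nabla\ell,\nabla\ell)=|RJ\nabla\ell|^2$. This quantity is
positive and does not depend on $t$. For a smooth function $u$ consider the
equation
$$
|RJ\nabla\ell|^2\,V_{tt}=(\tr B)\,\bar Pu-\tr\big(\cof B\cdot R[u]\big).
$$
The right-hand side has mean value zero in $t$ and vanishes where
$\omega=0$. Let $V(n,t)$ be the periodic solution with mean value zero, and
put $\tilde u=u+j^{-2}V(n,j\ell)$ on each disc. By \eqref{ah},
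$$
|\tilde u-u|+|P_{\tilde h_w}\tilde u-\bar Pu|\leq C\|u\|_{C^4}/j,
$$
where $C$ depends on the discs and cut-offs but not on $w$ or $u$.

Now let the radii of the discs tend to zero, and let the sets $\{\zeta=1\}$
and their opposites fill $S^2\setminus\Omega$ in measure. Then
$\bar B\to c\cof a_w$ boundedly in measure, uniformly in $w$. Taking $j$
large enough at each step, we obtain families $h_{l,w}$, $l=1,2,\dots$,
which tend to $h$ uniformly and equal $h$ on $\Omega$.

Let $w_l\to w$ and write $P_l=P_{h_{l,w_l}}$, $P=P_w$. The operators $P_l$
are uniformly elliptic, and for every smooth $u$ there are smooth $u_l$ with
\begin{equation}
\label{corr}
u_l\to u,\qquad P_lu_l\to Pu\qquad\mbox{in }L^2 .
\end{equation}

c) {\it Convergence of the force maps.} We need the classical estimate of
Bernstein and Talenti for equations in two variables. Let $\tr a=1$ and
$a\geq c_0\Id$. In an eigenbasis of $\nabla^2u$ one sees that
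$\tr(a\nabla^2u)\Delta u\geq c_0|\nabla^2u|^2+\det\nabla^2u$. On $S^2$ we
have $\int\det\nabla^2u=\frac12\int|\nabla u|^2$. Therefore
$$
\int(P_lu-2u)\Delta u\geq c_0\int|\nabla^2u|^2+\frac32\int|\nabla u|^2 .
$$
Since $u=\tr(a\nabla^2u)-(P_l-2)u$, it follows that
\begin{equation}
\label{h2}
\|u\|_{H^2}\leq C\|(P_l-2)u\|_{L^2}
\end{equation}
with $C$ independent of $l$. The same holds for $P$, so $P-2:H^2\to L^2$ is
invertible.

We claim that if $v_l\to v$ and $P_lv_l\to f$ in $L^2$, then $v\in H^2$ and
$Pv=f$. Indeed, applying \eqref{h2} to $v_l-u_l$ and using \eqref{corr}, we
get
$$
\|v-u\|_{L^2}\leq C\|f-2v-(P-2)u\|_{L^2}
$$
for every smooth $u$. It remains to let $u\to(P-2)^{-1}(f-2v)$ in $H^2$.

Next, for large $l$ and for $v$ orthogonal to the linear functions,
\begin{equation}
\label{unif}
\|v\|_{H^2}+|\lambda|\leq C\|P_lv+\langle\lambda,Y\rangle\|_{L^2}.
\end{equation}
Otherwise, along a subsequence, there are pairs $(v_l,\lambda_l)$ for which
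the left-hand side is $1$ and the norm on the right tends to zero. We may
assume that they converge in $L^2\times\R^3$. By the claim the limit solves
\eqref{border} with $f=0$, so it is zero. Then \eqref{h2} gives
$\|v_l\|_{H^2}\to0$, a contradiction.

The index is zero, so by \eqref{unif} the force maps $\psi_l$ of $P_l$ exist
and are bounded in $L^2$. Any weak limit $\psi$ satisfies
$\int\psi\otimes Y=\Id$ and $\int\psi Pu=\lim\int\psi_lP_lu_l=0$. Hence
$\psi=\psi_w$. On $\Omega$ all $\psi_l$ solve the same elliptic equation, so
they converge locally uniformly there. Since $W$ is compact, the force maps
$\psi_{h_{l,w}}$ exist for large $l$ and tend to $\psi_w$ on ${\cal N}$
uniformly in $w$.

d) {\it Polynomials.} Fix a large $l$. Replace $h_{l,w}$ by a partial sum of
high order of its expansion in spherical harmonics. Then restore the
$1$-jets on ${\cal N}$ by adding a small combination of fixed even
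polynomials. The change is arbitrarily small in $C^\infty$, uniformly in
$w$. This proves the proposition.

\section{Embedded solutions of genus $6k$}
\label{sec4}

\subsection{A tetrahedron in equilibrium}

Let $\Pi(y_1,y_2,y_3)=(y_3,y_1,y_2)$. We define contact points, normals, and
forces by
$$
\begin{array}{lll}
x=(4,-1,2), & \nu=(2,1,3), & F=(-1,-2,3),\\[1mm]
x'=x-\Pi x=(2,-5,3), & \nu'=(2,-1,1), & F'=(2,1,-1).
\end{array}
$$
The scalar products of the normals with the contact points are
$$
\begin{array}{c|cccccc}
 & x & \Pi x & \Pi^2x & x' & \Pi x' & \Pi^2x'\\ \hline
\nu & 13 & 5 & 12 & 8 & -7 & -1\\
\nu' & 11 & -1 & 0 & 12 & -1 & -11
\end{array}
$$
Applying the six maps $\pm\Pi^j$ to $(x,\nu/|\nu|,F)$ and
$(x',\nu'/|\nu'|,F')$, we obtain twelve triples $(x_e,n_e,F_e)$. The table
shows that $\langle n_e,x_e\rangle>\langle n_e,x_{e'}\rangle$ for
$e'\neq e$.

The vectors $2x_e$ are the twelve oriented edges of the tetrahedron
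$$
T=\{0,\ 2x,\ 2\Pi x,\ 2\Pi^2x\}.
$$
We need two properties of the three edges which issue from a vertex. By
symmetry it suffices to check them at $0$ and at $2x$.

\begin{itemize}
\item[(T1)] {\sl The three forces add up to zero.} Indeed,
$F+\Pi F+\Pi^2F=0$ and $-F-F'+\Pi^2F'=0$.

\item[(T2)] {\sl The three normals are linearly independent.} Indeed,
$|\det(\nu,\Pi\nu,\Pi^2\nu)|=18$ and $|\det(\nu,\nu',\Pi^2\nu')|=8$.
\end{itemize}

Let us construct an ovaloid with normal $n_e$ at $x_e$ for every $e$. For
small $\rho_0>0$, the support function of the convex hull of the points
$x_e-\rho_0n_e$ equals $\langle x_e-\rho_0n_e,n\rangle$ near $n_e$. Average
it over $SO(3)$ with a smooth conjugation invariant probability density
supported near the identity. Averaging preserves convexity and multiplies
linear functions by a constant close to $1$. Divide by this constant and add
$\rho_0$. We obtain a smooth even function $h$ with $R[h]\geq\rho_0\Id$ and
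$$
h=\langle x_e-\rho_0n_e,n\rangle+\rho_0\quad\mbox{near }n_e .
$$
So $\partial K_h$ has normal $n_e$ at $x_e$, and the coefficient of $P_h$
equals $\frac12\Id$ near $n_e$.

In the basis $x,\Pi x,\Pi^2x$, the convex hull of the $x_e$ lies in the set
$|y_1|+|y_2|+|y_3|+|y_1+y_2+y_3|\leq2$, whose only integer points are $0$
and the $x_e$. We take $K_h$ so close to this hull that it contains no other
integer points.

Now we turn the normals into the forces. Start with $a=\Id$ and $\mu=n$, and
put $s=n_3/\sqrt{n_1^2+n_2^2}$. The vectors $\nu$ and $F$ both have
$s=3/\sqrt5\in(1.3,1.36)$. The vectors $\Pi^2\nu'=(-1,1,2)$ and
$\Pi^2F'=(1,-1,2)$ both have $s=\sqrt2>1.4$.

Apply Proposition \ref{prop1} to the caps $\{s\geq1.2\}\supset\{s\geq1.3\}$
and the rotation which takes $\nu$ to $F$. Apply it again to
$\{s\geq1.36\}\supset\{s\geq1.4\}$, so that the total rotation is a
half-turn. Transport these changes by the maps $\pm\Pi^j$. The six outer
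caps are disjoint, because their radii are less than $\pi/4$. As a result,
near each $n_e$ we have
\begin{equation}
\label{big}
a=\Id,\qquad \mu=c_eB_en,\qquad B_en_e=F_e/|F_e|,
\end{equation}
where $c_e>0$ and $B_e$ is a rotation.

\subsection{Chains of tetrahedra}

\begin{proposition}
\label{prop3}
For every $k\geq1$ there is a balanced family in which all $h_w$ are
polynomials and the first Betti number of the graph is $6k$.
\end{proposition}

{\it Proof.} For $1-k\leq l\leq k$ put
$$
T_l=T+2(l-1)x\quad(l\mbox{ odd}),\qquad T_l=-T+2lx\quad(l\mbox{ even}).
$$
Then $T_{1-l}=-T_l$, and $T_l$ and $T_{l+1}$ have exactly one common vertex,
$2lx$. The edges of these tetrahedra form a graph with $6k+1$ vertices and
$12k$ edges, whose first Betti number is $6k$.

In the basis $2x,2\Pi x,2\Pi^2x$ the vertices have the form $(j,0,0)$,
$(2j,\pm1,0)$, or $(2j,0,\pm1)$. The difference of two of them is one of the
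vectors $2x_e$ exactly when they belong to the same $T_l$. So (B1) holds for
$K_h$.

To control the forces on different edges independently, we separate their
normals. Consider the tetrahedra close to $T$, up to translations, whose
halved edge vectors lie on $\partial K_h$. Their vertices can be placed one
after another. By (T2), at each step the at most three conditions on the new
vertex are independent. Hence these tetrahedra form a manifold, and the
normal corresponding to any given edge defines a submersion of it to $S^2$.

Choose a curve $T(t)$ in this manifold, with $T(0)=T$, such that its normals
satisfy $\dot n_e(0)\neq0$ for all $e$. Choose a one-parameter group of
rotations $O(t)$ such that, for all $e$, the velocity at $t=0$ of
$$
m_e(t)=B_e^{-1}O(t)F_e/|F_e|
$$
is linearly independent of $\dot n_e(0)$. Generic choices have these
properties. Note that $m_e(0)=n_e$ and that the forces $O(t)F_e$ still
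satisfy (T1).

As $t\to+0$, the triangle $n_e,n_e(t),m_e(t)$, enlarged $1/t$ times, has a
nondegenerate limit. So there is a circle of radius $O(t)$ through $n_e(t)$
and $m_e(t)$ which bounds a small closed cap not containing $n_e$. Enlarging
this cap slightly, we obtain concentric caps $C'_e(t)\subset C_e(t)$ which
still do not contain $n_e$. For opposite edges we take opposite caps. Choose
small numbers $t_1\gg t_2\gg\dots\gg t_k>0$ so that all the caps $C_e(t_l)$
are disjoint and lie where \eqref{big} holds and $R[h]=\rho_0\Id$.

For $1\leq l\leq k$ replace $T_l$ by a translate of $(-1)^{l-1}T(t_l)$,
keeping the vertex $0$ and the incidences. Put $T_{1-l}=-T_l$ again. This
defines the points $p_i$ and the normals $n_{ij}$. Conditions (B1) for $K_h$
and (T2) persist. Condition (B2) follows from (T2), because the vertices can
be ordered so that each one is joined to earlier ones only by edges of a
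single tetrahedron.

To the edge with normal $n_{ij}=n_e(t_l)$ we assign the force
$F_{ij}(0)=O(t_l)F_e$. Then $\sum_jF_{ij}(0)=0$ for all $i$. The graph is
connected and $\sum w_i=0$. Hence these forces extend to affine functions of
$w$ such that
$$
F_{ij}=-F_{ji}=-F_{-i,-j},\qquad \sum_jF_{ij}(w)=w_i .
$$

Let $W$ be small. For $w\in W$ the point $B_e^{-1}F_{ij}(w)/|F_{ij}(w)|$ is
close to $m_e(t_l)$. Move the centre of the caps $C'_e(t_l)\subset C_e(t_l)$
slightly, and continuously in $w$, so that a rotation about it takes
$n_{ij}$ to this point. Apply Proposition \ref{prop1} in all these caps,
symmetrically in opposite ones. Then $\mu(n_{ij})$ becomes a positive
multiple of $F_{ij}(w)$.

Dividing the operator by $\tr a$, we obtain an admissible operator $P_w$.
Its force map is $\psi_w=\frac12(\tr a)\mu$, since this equals $n$ on the
support of $Y$. Near the points $n_{ij}$ we have $P_w=P_h$. There are
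positive continuous functions $f_{ij}$ with
$f_{ij}(w)\psi_w(n_{ij})=F_{ij}(w)$, and therefore
$$
\sum_jf_{ij}(w)\psi_w(n_{ij})=w_i .
$$
Proposition \ref{prop2} with ${\cal N}=\{n_{ij}\}$ and small $\sigma$ now
gives polynomials $h_w$ which satisfy (B1) and (B3). This proves the
proposition.

\medskip

By Theorem \ref{thm2} in \S\ref{sub61}, every balanced family yields a
closed embedded solution of \eqref{main} with $\cH=\cH_{h_w}$ for some $w$.
For an even polynomial $h_w$ this function is positive, even, and rational.
We arrive at the main result.

\begin{theorem}
\label{thm1}
For every $k\geq1$ there are a positive real-analytic function $\cH$ on
$S^2$ with $\cH(-n)=\cH(n)$, and a closed connected embedded surface of
genus $6k$ in $\R^3$ whose mean curvature equals $\cH(N)$.
\end{theorem}

\begin{corollary}
The Guan--Guan sphere is in general not the only closed embedded solution of
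\eqref{main}. In particular, the assumption on reflections in
\cite[Corollary 2.11]{BGM} cannot be omitted.
\end{corollary}

\section{Final remarks and open questions}
\label{sec5}

Multiplying the equilibrium conditions $\sum_jF_{ij}=0$ by $p_i$ and adding
them, we get
$$
\sum_{\rm edges}\langle F_{ij},p_j-p_i\rangle=0 .
$$
If the forces point along the normals, then every term is positive. This is
the form which the Alexandrov theorem takes for clusters. In our tetrahedron
$\langle F,x\rangle=4$ and $\langle F',x'\rangle=-4$, so half of the forces
make obtuse angles with their edges.

The function $\cH$ in Theorem \ref{thm1} depends on $k$, oscillates rapidly,
and is not close to a constant. We do not know the answers to the following
questions:

\begin{enumerate}
\item is there an embedded torus satisfying \eqref{main} with even $\cH$,
and which genera occur;

\item does the Alexandrov theorem hold for even $\cH$ which are
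$C^\infty$-close to a constant;

\item can the genus of embedded solutions be unbounded for a single even
$\cH$?
\end{enumerate}

\section{Appendices}
\label{sec6}

\subsection{Gluing a balanced family}
\label{sub61}

\begin{theorem}
\label{thm2}
For every balanced family there is $w\in W$ such that \eqref{main} with
$\cH=\cH_{h_w}$ has a closed connected embedded solution whose genus is the
first Betti number of the graph.
\end{theorem}

{\it Proof.} Fix $\alpha\in(0,1)$ and put $\delta=\eps^{3/4}$. We shall
choose constants $r_0$, $A$, $A'$ in this order, and then take $\eps>0$
small. All estimates are uniform in $w$. We write $h$, $P$, $\psi$ for
$h_w$, $P_{h_w}$, $\psi_{h_w}$. For any surface we put
$$
M=\varkappa_1+\varkappa_2-2\cH_h(N).
$$
The construction is symmetric about the origin. We carry it out for one edge
of each opposite pair and reflect the result.

a) {\it The unknowns.} For an edge $e=ij$ put
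$$
\eps_e=\eps\,f_{ij}(w)\,(q\det R[h])(n_{ij}),\qquad
d_e=2\eps_e\log(2/\eps_e).
$$
For functions of $(s,\theta)\in\R\times S^1$ we use the norms
$$
\|\varphi\|_{l,\tau}=\sup_{s_0}\,(\eps\cosh s_0)^{-\tau}
\|\varphi\|_{C^{l,\alpha}(|s-s_0|\leq1)} .
$$
The unknowns are the parameter $w\in W$, functions $\varphi_e$, and
functions $v_i$ on $S^2$ which are orthogonal to the linear functions and
satisfy $v_{-i}(n)=v_i(-n)$. We require that
$$
\|\varphi_e\|_{2,5/4}\leq A\delta,\qquad
\|v_i\|_{C^{2,\alpha}}\leq A'\delta .
$$
These data form a convex set ${\cal X}$, which is compact in the topology of
local $C^2$-convergence.

b) {\it The surface.} Let $S_i$ be the $C^{2,\alpha}$ ovaloid with support
function $h+v_i+\langle p_i+b_i,n\rangle$. For an edge $e=ij$ the signed
distance between the bodies bounded by $S_i$ and $S_j$ is
$$
\max_n\,\big[\langle p_j+b_j-p_i-b_i,n\rangle-2h(n)-v_i(n)-v_j(-n)\big].
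$$
For $v=0$ and $b=0$ this maximum is zero, is nondegenerate, and is attained
only at $n_{ij}$. Its differential in $b$ is the form in (B2). By the
implicit function theorem there is a unique small $b$, orthogonal to the
common kernel of these forms, for which all the distances equal $d_e$. It is
continuous in $(w,v)$, and $b_{-i}=-b_i=O(\delta)$.

Fix $e$. Take Cartesian coordinates $(y,z)\in\R^2\times\R$, depending
continuously on the data, whose $z$-axis is the common perpendicular of
$S_i$ and $S_j$ and whose origin is its midpoint. Put $r=|y|$. Near the
origin the two ovaloids are the graphs $z=\pm(d_e/2+g_\pm(y))$. The
functions $g_\pm$ are uniformly bounded in $C^{2,\alpha}$ and satisfy
$C^{-1}r^2\leq g_\pm\leq Cr^2$. We omit the sign $\pm$ when possible.

The catenoid $(y,z)=\eps_e(e^{i\theta}\cosh s,\,s)$ consists of the graphs
$z=\pm c(r)$, where
$$
c(r)=\eps_e\,{\rm arccosh}(r/\eps_e)=d_e/2+\eps_e\log r+O(\eps^3/r^2).
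$$
Fix a smooth vector field $Z(s,\theta)$ which is transversal to the
catenoid, points to the side containing the axis, and equals
$\pm\partial_z$ for $\cosh s\geq2$. The linearization of
$\varkappa_1+\varkappa_2$ for the displacement $\varphi Z$ is
$$
\cJ\varphi=r^{-2}\Big(\partial_s^2+\partial_\theta^2+\frac2{\cosh^2s}\Big)
\big(|\langle Z,N\rangle|\,\varphi\big).
$$
By Proposition \ref{prop4} below, $\cJ$ has a right inverse $G$ with
$\|Gf\|_{2,5/4}\leq C\|f\|_{0,-3/4}$, where $C$ does not depend on $\eps$.

Let $\zeta(s)$ be a cut-off function which equals $0$ for $\cosh s\leq2$ and
$1$ for $\cosh s\geq3$. Let $\chi(r)$ be a fixed cut-off function of $r/r_0$
which equals $1$ for $r\leq r_0$ and $0$ for $r\geq2r_0$. Over $r\leq r_0$
we replace the two ovaloids by the catenoid displaced by
$(\zeta g+\varphi_e)Z$. For $r\geq3\eps_e$ this gives the graphs
\begin{equation}
\label{graphs}
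z=\pm(d_e/2+g+\chi U),\qquad U=c-d_e/2+\varphi_e,
\end{equation}
and we use the same formula for $r_0\leq r\leq2r_0$. Doing this for all
edges, we obtain a closed connected surface $\Sigma$ of the required genus.

This surface is embedded. For $r\leq4\eps_e$, after enlargement by
$1/\eps_e$, it is $C^2$-close to a fixed piece of the catenoid. The two
graphs \eqref{graphs} lie on opposite sides of the plane $z=0$. For
$r\leq r_0$ this follows from
$$
g+c\geq C^{-1}(r^2+\eps),\qquad
|\varphi_e|\leq CA\eps^{3/4}r^{5/4}\leq CA\eps^{3/8}(r^2+\eps),
$$
and for $r\geq r_0$ from $U=O(\delta)$. By (B1), for small $r_0$ the necks
are far from each other and from the remaining ovaloids, and the ovaloids
are disjoint.

c) {\it The error on a neck.} Put $D=M(\Sigma)-\zeta M(S)$, where $M(S)$ is
evaluated at the point of $S_i$ or $S_j$ with the same $y$. We claim that
\begin{equation}
\label{inner}
\|\chi(2r)(D-\cJ\varphi_e)\|_{0,-3/4}\leq C(\delta+r_0A\delta+A^2\delta^2),
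\end{equation}
where $C$ does not depend on $r_0$, $A$, or $A'$.

For a graph $z=\pm u(y)$ we have
$M=\sum a^{lm}(\nabla u)u_{lm}-b(\nabla u)$, with smooth $a$ and $b$ and
$a(0)=\Id$. For $3\eps_e\leq r\leq r_0$ we have
$$
|\nabla U|+r|\nabla^2U|\leq C\Lambda,\qquad
\Lambda=\eps/r+A\delta r^{1/4}.
$$
Since $|\nabla g|\leq Cr$ and $|\nabla^2g|\leq C$,
\begin{equation*}
\begin{split}
D-a(\nabla U)\nabla^2U={}&[a(\nabla g+\nabla U)-a(\nabla g)]\nabla^2g
+[a(\nabla g+\nabla U)-a(\nabla U)]\nabla^2U\\
&-[b(\nabla g+\nabla U)-b(\nabla g)]=O(\Lambda).
\end{split}
\end{equation*}
The catenoid is minimal, so
$a(\nabla U)\nabla^2U=\cJ\varphi_e+O(A^2\delta^2r^{-1/2})$.

For $r\leq4\eps_e$, each of the terms $\zeta g$, $\cH_h(N)$, and $M(S)$
contributes $O(1)=O(\Lambda)$, and the quadratic remainder in $\varphi_e$
has the same bound as before. These estimates also hold for the local
$C^\alpha$-norms in $(s,\theta)$. Multiplying them by $r^{3/4}$ and using
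$\eps r^{-1/4}\leq C\delta$, we obtain \eqref{inner}.

d) {\it The fixed point.} Let $D_i$ be the sum of the functions
$(1-\chi(4r))D$ over the half-necks attached to $S_i$. We regard $D_i$ and
$M_i=M(S_i)$ as functions on $S^2$ by means of the Gauss map of $S_i$. By
\eqref{graphs} and \eqref{lin},
\begin{equation}
\label{outer}
\|D_i\|_{C^\alpha}\leq C(r_0,A)\,\delta,\qquad
\|Pv_i+M_i/q\|_{C^\alpha}\leq C(A'\delta)^2 .
\end{equation}
We define new data by
$$
\hat\varphi_e=-G\big(\chi(2r)(D-\cJ\varphi_e)\big),
$$
$$
P\hat v_i+\langle\lambda_i,Y\rangle=Pv_i+\frac{M_i+D_i}{q},\qquad
\hat w={\rm pr}_W\Big(w+\frac{\lambda}{2\pi\eps}\Big).
$$
Here $(\hat v_i,\lambda_i)$ is found from \eqref{border}, and ${\rm pr}_W$
is the nearest point projection onto $W$.

By \eqref{inner} we can choose $r_0$ small and then $A$ large so that
$\|\hat\varphi_e\|_{2,5/4}\leq A\delta$ for small $\eps$. By \eqref{outer}
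we can then choose $A'$ so that $\|\hat v_i\|_{C^{2,\alpha}}\leq A'\delta$.
We obtain a map ${\cal X}\to{\cal X}$.

This map is continuous. Indeed, if the data converge in ${\cal X}$, then the
right-hand sides have supports in a fixed compact set, converge uniformly,
and are bounded in $C^\alpha$. So they converge in $C^{\alpha/2}$, where the
linear solution operators are also continuous.

By the Schauder--Tychonoff theorem there is a fixed point. At this point
\begin{equation}
\label{fixed}
D=0\ \mbox{ for }r\leq r_0/2,\qquad M_i+D_i=q\langle\lambda_i,Y\rangle .
\end{equation}
If $\lambda=0$, then $M(\Sigma)=0$. Indeed, for $r\leq r_0/2$ we then have
$D=D_i=M_i=0$, and elsewhere $M(\Sigma)=M_i+D_i=0$.

e) {\it The computation of $\lambda$.} From now on the constants may depend
on $r_0$, $A$, and $A'$. By \eqref{border} and \eqref{outer},
$$
\lambda_i=\int_{S^2}\psi D_i/q+O(\delta^2).
$$
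Consider the contribution of one edge $e=ij$. Let $g^0(y)$ describe
$\partial K_h$ as a graph over its tangent plane with normal $n_{ij}$. After
identifying the $y$-planes by a small rotation, we have $g-g^0=O(\delta)$ in
$C^2$. Let $\cL$ be the linearization of $M$ at $g^0$. Its principal part at
$y=0$ is the Laplacian.

Define the vector function $\Psi(y)$ so that $\Psi\,dy$ is the pull-back of
the measure $(\psi/q)\,d{\rm area}$ by the Gauss map of this graph. The
Jacobian of the Gauss map is $1/\det R[h]$, so
$$
\eps_e\Psi(0)=\eps f_{ij}\psi(n_{ij}).
$$
A compactly supported variation $u$ of the graph produces a variation
$\dot h$ of the support function, and $\cL u=-qP\dot h$ by \eqref{lin}.
Hence $\int\Psi\,\cL u\,dy=-\int\psi P\dot h=0$, that is, $\cL^*\Psi=0$.

Put $r_1=\sqrt\eps$. By \eqref{fixed}, the contribution of $e$ equals
$$
\int_{r\geq r_1}\Psi D\,dy+O(\delta^2).
$$
For $r_1\leq r\leq2r_0$, the Taylor formula gives
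$D=\cL(\chi U)+O\big((\Lambda^2+\delta\Lambda)/r\big)$. The integral of the
remainder is
$$
O(\eps^2/r_1+\delta^2+\delta\eps|\log\eps|)=O(\eps^{3/2}).
$$
On the circle $r=r_1$ we have $U=O(\eps|\log\eps|)$ and
$\nabla U=\eps_e\,y/r^2+O(\delta r_1^{1/4})$. By the Green formula,
$$
\int_{r\geq r_1}\Psi\,\cL(\chi U)\,dy=-2\pi\eps_e\Psi(0)+O(\eps^{11/8}).
$$
Summing over the edges at $i$, we find that
$$
w_i+\frac{\lambda_i}{2\pi\eps}
=w_i-\sum_jf_{ij}(w)\psi(n_{ij})+O(\eps^{3/8}).
$$
By (B3) and the compactness of $W$, this collection lies in $W$ for small
$\eps$. So the equation $\hat w=w$ gives $\lambda=0$. Thus $\Sigma$ solves
\eqref{main}, and it is smooth by elliptic regularity. This proves the
theorem.

\subsection{The Jacobi operator of the catenoid}
\label{sub62}

The following fact is standard in gluing constructions (compare \cite{MP}).

\begin{proposition}
\label{prop4}
Let $1<\tau<2$. The operator
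$\partial_s^2+\partial_\theta^2+2\cosh^{-2}s$ on $\R\times S^1$ has a
bounded right inverse from $(\cosh s)^\tau C^{0,\alpha}$ to
$(\cosh s)^\tau C^{2,\alpha}$.
\end{proposition}

{\it Proof.} Let $|f|\leq\cosh^\tau s$. The Fourier coefficients in $\theta$
must satisfy
$$
\varphi_l''-(l^2-2\cosh^{-2}s)\varphi_l=f_l .
$$
For $|l|\geq2$ the coefficient in brackets is positive, and
$$
(\partial_s^2-l^2+2\cosh^{-2}s)\cosh^\tau s\leq-(l^2-2-\tau)\cosh^\tau s .
$$
By the maximum principle there is a unique solution with growth
$O(\cosh^\tau s)$, and it satisfies
$|\varphi_l|\leq(l^2-2-\tau)^{-1}\cosh^\tau s$. These bounds are summable in
$l$.

For $|l|\leq1$ take the solution with $\varphi_l(0)=\varphi_l'(0)=0$. For
$s\geq0$ it satisfies
$$
|\varphi_l(s)|\leq\int_0^s\sinh(s-t)
\big(\cosh^\tau t+2\cosh^{-2}t\,|\varphi_l(t)|\big)\,dt .
$$
Since $\tau>1$, the Gronwall inequality for $e^{-\tau s}|\varphi_l|$ gives
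$|\varphi_l|\leq C\cosh^\tau s$. The case $s\leq0$ is the same.

The sum of the Fourier series is a continuous weak solution which depends
linearly on $f$ and is bounded by $C\cosh^\tau s$. The interior Schauder
estimates complete the proof.

\end{document}
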